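\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem*{remarks}{Remarks}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
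\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rk}{rk}

\title{Non-self-dual hypergeometric motives\\ over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq3$ we construct infinitely many motives of rank $n$ over $\QQ$ with Hodge--Tate weights $0,1,\dots,n-1$ and monodromy group $\GL_n$. The same construction shows that, for $\ell>2$, every odd semisimple representation modulo $\ell$ of the Galois group of a totally real field becomes automorphic over a totally real extension. No self-duality is assumed.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A motive is called regular if its Hodge--Tate weights are distinct. Irreducible regular motives of rank $n$ are expected to correspond to the cuspidal cohomology of $\GL_n$. Over a totally real field, their usual sources, such as Hilbert modular forms and the Dwork family, give motives which are self-dual up to a twist. This leaves two questions open.

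The first is whether there is a regular motive of rank $n$ over $\QQ$ whose monodromy group is all of $\GL_n$. B.\,van Geemen and J.\,Top \cite{vGT} found non-self-dual examples for $n=3$. We know of no earlier example with $n\geq4$.

The second is the potential form of Serre's conjecture for $\GL_n$ (compare \cite{AS}): does an odd representation modulo $\ell$ of the Galois group of a totally real field come from a cusp form after a totally real extension? R.\,Taylor \cite{Taylor02,Taylor06} treated $n=2$. The results of \cite{HSBT,BLGHT,BLGGT} in higher rank assume self-duality up to a twist. L.\,Qian \cite{Qian} removed this assumption over imaginary CM fields.

In this article we answer the first question for all $n\geq3$, and the second for all $n\geq3$ and all odd $\ell$.

We write $G_F$ for the absolute Galois group of a field $F$, and $\eps$ for the cyclotomic character, which has Hodge--Tate weight $-1$. Frobenius elements are geometric. Let $F$ be totally real, let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\Ad_F)$, and let $\iota:\ov\QQ_\ell\simeq\CC$. We denote by $r_\iota(\Pi)$ the representation of $G_F$ attached to $\Pi$ in \cite{HLTT,Scholze}, and by $\ov r_\iota(\Pi)$ its semisimplified reduction. An involution in characteristic $\neq2$ is \emph{balanced} if the multiplicities of its eigenvalues $1$ and $-1$ differ by at most one. A representation of $G_F$ is \emph{odd} if it sends every complex conjugation to a balanced involution.

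\begin{theorem}\label{th:motives}
Let $n\geq3$ and $E=\QQ(\sqrt{-3})$. There are infinitely many compatible systems $(M_\lambda)$ of $n$-dimensional $E_\lambda$-representations of $G_\QQ$, no two of which are twists of each other, with the following properties for every finite place $\lambda$ of $E$.
\begin{enumerate}[\rm(a)]
\item $M_\lambda$ is pure of weight $n-1$. It is cut out, by a finite group of automorphisms, of the compactly supported cohomology of a smooth affine variety over $\QQ$.
\item $M_\lambda$ is de Rham, with Hodge--Tate weights $0,1,\dots,n-1$.
\item The image of $G_\QQ$ is Zariski dense in $\GL(M_\lambda)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:potential}
Let $F$ be a totally real field and $F^{\mathrm{av}}/F$ a finite extension. Let $n\geq3$, let $\ell$ be an odd prime, and fix $\iota:\ov\QQ_\ell\simeq\CC$. Let
\[
\ov\rho:G_F\longrightarrow\GL_n(\ov\FF_\ell)
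\]
be continuous, semisimple and odd. Then there are a totally real finite Galois extension $F'/F$, linearly disjoint from $F^{\mathrm{av}}$, and a regular algebraic cuspidal automorphic representation $\Pi$ of $\GL_n(\Ad_{F'})$ of weight $0$, such that $\ov r_\iota(\Pi)\simeq\ov\rho|_{G_{F'}}$.
\end{theorem}

\begin{corollary}
For every $n\geq3$ there are a totally real field $F'$, a regular algebraic cuspidal automorphic representation $\Pi$ of $\GL_n(\Ad_{F'})$ of weight $0$, and an isomorphism $\iota:\ov\QQ_\ell\simeq\CC$, such that the image of $r_\iota(\Pi)$ is Zariski dense in $\GL_n$.
\end{corollary}

\begin{remarks}\mbox{}
\begin{enumerate}[\rm(i)]
\item Property (c) implies that $M_\lambda$ is not self-dual up to a twist on any open subgroup of $G_\QQ$. Non-self-dual regular representations can also be obtained by induction or by tensor products, as in \cite{RW}, but their monodromy groups are smaller.

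\item Oddness is necessary in Theorem \ref{th:potential}, by a theorem of A.\,Caraiani and B.\,Le Hung \cite{CLH}. The theorem does not follow from \cite{Qian} by descent, because the automorphic representation obtained there over a CM field need not be invariant under complex conjugation.

\item The new ingredient is a family of motives. Take a hypergeometric motive whose exponents at $\infty$ are its exponents at $0$ shifted by $1/2$. Complex conjugation of the base field then has the same effect as $t\mapsto1/t$, up to a quadratic twist. The family therefore descends to a norm-one torus over a totally real field, while its coefficient field stays imaginary. Character sums on such tori appear in \cite{Katz93}.

\item The passage from a family of motives to potential automorphy follows the two-prime method of \cite{Taylor02,HSBT}, in the form used in \cite{Qian}. In particular we rely on the automorphy lifting theorem of \cite{ACC}. The use of the classification of groups generated by transvections to compute residual monodromy goes back to \cite{BLGHT,Qian}.

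\item The method does not apply to $\ell=2$, where the shift by $1/2$ disappears. We do not prove that the motives of Theorem \ref{th:motives} are automorphic over $\QQ$.
\end{enumerate}
\end{remarks}

\section{Descent of hypergeometric sheaves to a norm-one torus}\label{sec:descent}

We fix integers $n\geq3$ and $N\geq6$. Let $K=\QQ(\zeta_N)$ and let $K^+$ be its maximal totally real subfield. A second copy $E$ of $\QQ(\zeta_N)$ serves as field of coefficients. We set $\Delta=\mu_N(K)\times\{\pm1\}$, and we define $\kappa:\Delta\to E^*$ by $\kappa(\xi,s)=\xi s$. In the equations below, $x_n$ stands for $z^N$, and $(\xi,s)\in\Delta$ acts by $(z,y)\mapsto(\xi z,sy)$.

We first recall some results of N.\,Katz. Consider the family of affine $(n-1)$-folds
\begin{equation}\label{eq:split}
x_1\cdots x_n=t,\qquad y^2=\prod_{i=1}^n(1-x_i)\neq0,\qquad t\in\PP^1\smallsetminus\{0,1,\infty\},
\end{equation}
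with coordinates $x_1,\dots,x_{n-1},z,y$. For a place $\lambda\mid\ell$ of $E$, let $\cH_\lambda$ be the $\kappa$-eigenspace of its relative cohomology with compact support in degree $n-1$. Let $\varphi$ be the quadratic character. Then $\cH_\lambda$ is the multiplicative convolution of $n-1$ copies of the rank-one sheaf $\varphi(1-x)$ and one copy of $\chi(x)\varphi(1-x)$, with $\chi$ of order $N$. It is thus a hypergeometric sheaf with the disjoint lists of characters $(1,\dots,1,\chi)$ and $(\varphi,\dots,\varphi,\chi\varphi)$. By \cite[Th.\,8.4.2]{Katz90} and \cite[\S4]{Katz09}, it has the following properties.
\begin{enumerate}[\rm(H1)]
\item The $\kappa$-eigenspace vanishes in all other degrees. The sheaf $\cH_\lambda$ is lisse of rank $n$ on $\PP^1\smallsetminus\{0,1,\infty\}$ over $\cO_K[1/2N\ell]$. It is pure of weight $n-1$, and geometrically irreducible in each characteristic.
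\item Over $\CC$, its monodromy group is generated by two matrices $A,B$ with $\rk(A-B)=1$, whose characteristic polynomials are
\[
(X-1)^{n-1}(X-\zeta)\quad\text{and}\quad(X+1)^{n-1}(X+\zeta),
\]
for a primitive $N$-th root of unity $\zeta$. By Levelt's theorem \cite[Th.\,3.5]{BH}, we may take for $A,B$ the companion matrices.
\item At a place of $K$ with residue field $\FF_p$, the trace of Frobenius at $t\in\FF_p\smallsetminus\{0,1\}$ is $(-1)^{n-1}S_\chi(t)$, where $\chi:\FF_p^*\to E^*$ has order $N$ and
\[
S_\chi(t)=\sum_{x_1\cdots x_n=t}\chi(x_n)\prod_{i=1}^n\varphi(1-x_i)\qquad(x_i\in\FF_p^*,\ \varphi(0)=0).
\]
\end{enumerate}

Let $T$ be the norm-one torus of $K/K^+$. It is the form of $\mathbb{G}_m$ over $K^+$ for which complex conjugation $c$ acts semilinearly on $K[u,u^{-1}]$ by $c(u)=u^{-1}$. Let $U\subset T$ be the open set $u^2\neq1$. It is a rational curve over $K^+$. We set $\delta=\zeta_N-\zeta_N^{-1}\in K$ and consider the family $Z\to U_K$ defined by
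\begin{equation}\label{eq:family}
x_1\cdots x_n=u^2,\qquad y^2=\delta^nu^{-1}\prod_{i=1}^n(1-x_i)\neq0 .
\end{equation}

\begin{lemma}\label{lem:descent}
The family \eqref{eq:family} descends to a family $Z\to U$ over $K^+$, and each element of $\Delta$ acts on it by an automorphism defined over $K^+$.
\end{lemma}

\begin{proof}
Let $c$ act semilinearly, inverting $u,x_1,\dots,x_{n-1},z$ and fixing $y$. The first equation is preserved. Since $c(\delta)=-\delta$, the right-hand side of the second one is sent to
\[
(-\delta)^nu\prod_{i=1}^n(1-x_i^{-1})=\frac{\delta^nu}{x_1\cdots x_n}\prod_{i=1}^n(1-x_i)=\delta^nu^{-1}\prod_{i=1}^n(1-x_i).
\]
So $c$ is a descent datum on the affine variety $Z$. For $\xi\in\mu_N(K)$ we have $c(\xi z)=\xi^{-1}z^{-1}=(\xi z)^{-1}$. Hence $c$ commutes with $z\mapsto\xi z$. It also commutes with $y\mapsto-y$.
\end{proof}

Let $M_\lambda$ be the $\kappa$-eigenspace of the relative cohomology with compact support of $Z\to U$ in degree $n-1$. It is an $E_\lambda$-sheaf on the curve $U$ over $K^+$. Comparing \eqref{eq:split} with \eqref{eq:family}, we find
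\begin{equation}\label{eq:pullback}
M_\lambda|_{U_K}\simeq(u\mapsto u^2)^*\cH_\lambda\otimes\varphi(\delta^nu).
\end{equation}
Hence $M_\lambda$ is lisse of rank $n$ and pure of weight $n-1$. For a field $L\supset K^+$ and $u\in U(L)$, we denote by $M_{u,\lambda}$ its fibre, which is a representation of $G_L$.

Each fibre $Z_u$ has a $\Delta$-equivariant smooth projective compactification whose boundary is a normal crossing union of smooth $\Delta$-stable divisors. We call such a compactification \emph{good}. Suppose that $L$ is a number field, and spread out a good compactification. By (H1) and the Lefschetz trace formula, outside a finite set of places and the places above $\ell$, the characteristic polynomials of Frobenius on $M_{u,\lambda}$ lie in $E[X]$ and do not depend on $\lambda$. Thus $(M_{u,\lambda})_\lambda$ is a compatible system.

\section{Hodge numbers, complex conjugation and determinant}\label{sec:hodge}

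\begin{lemma}\label{lem:hodge}
Let $L\supset K^+$ be a number field and let $u\in U(L)$.
\begin{enumerate}[\rm(i)]
\item The representation $M_{u,\lambda}$ is de Rham. Its Hodge--Tate weights are $0,1,\dots,n-1$ for every embedding of $L$ in $\ov E_\lambda$.
\item For every real point of $U$, complex conjugation acts on the fibre of $M_\lambda$ by a balanced involution.
\item The character $\eta=\eps^{n(n-1)/2}\det M_\lambda$ of $\pi_1(U)$ satisfies $\eta^{2N}=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $K$ and $E$ in $\CC$ in any way. By purity, the $\kappa$-eigenspace attached to \eqref{eq:split} is a polarizable complex variation of Hodge structure. Its types $(p,q)$ satisfy $p+q=n-1$ and $p,q\geq0$.

We use the formula of R.\,Fedorov \cite{Fedorov}, as written in \cite[\S1, Rem.\,(ii)]{SY}. Let $(\alpha_k)$ and $(\beta_k)$ be disjoint non-decreasing lists of $n$ exponents in $[0,1)$. Then the Hodge filtration of the associated hypergeometric variation jumps, up to a common shift, at the numbers
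\[
\#\{i\mid\beta_i<\alpha_k\}-k\qquad(k=1,\dots,n),
\]
counted with multiplicity. After replacing our variation by its complex conjugate if necessary, its exponents are $(0,\dots,0,a)$ and $(\frac12,\dots,\frac12,a+\frac12)$ with $0<a<\frac12$. No $\beta_i$ is smaller than an $\alpha_k$, so the $n$ jumps are distinct. Each type $(p,n-1-p)$ with $0\leq p\leq n-1$ therefore occurs once. Every complex fibre of \eqref{eq:family} is $\Delta$-equivariantly isomorphic to a fibre of \eqref{eq:split}, so (i) follows from the de Rham comparison theorem.

At a real point $u$, complex conjugation on $Z_u(\CC)$ commutes with $\Delta$ by Lemma \ref{lem:descent}. The $\CC$-linear involution that it induces on cohomology thus preserves the $\kappa$-eigenspace. It exchanges the lines of types $(p,q)$ and $(q,p)$, which gives (ii).

By (H2) and \eqref{eq:pullback}, $\eta^{2N}$ is trivial on the geometric fundamental group. It is then enough to check (iii) at one point $u\in U(K^+)$. There $\eta$ is a de Rham character of $G_{K^+}$ with Hodge--Tate weights $0$, by (i), so it has finite order. Its values on Frobenius elements lie in $E$, and every root of unity in $E$ has order dividing $2N$.
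\end{proof}

\section{Monodromy modulo $\lambda$}\label{sec:monodromy}

In this section we make the following assumption on the place $\lambda\mid\ell$.

\begin{assumption}\label{ass:split}
The prime $\ell$ does not divide $2N$, and no power of $\ell$ is congruent to $-1$ modulo $N$.
\end{assumption}

Let $k=\FF_\ell(\zeta)$ be the residue field of $\lambda$. We choose a $\pi_1(U)$-stable lattice in $M_\lambda$ and a basis of it. Reduction gives a representation $\ov M_\lambda:\pi_1(U)\to\GL_n(k)$.

\begin{lemma}\label{lem:monodromy}
The image under $\ov M_\lambda$ of the geometric fundamental group of $U$ contains $\SL_n(k)$.
\end{lemma}

\begin{proof}
Let $G\subset\GL_n(k)$ be generated by the reductions of $A$ and $B$, which we denote by the same letters. It acts on $V=\ov k{}^n$. A \emph{pseudo-reflection} is an element $g$ with $\rk(g-1)=1$, and a \emph{transvection} is a unipotent pseudo-reflection. For a suitable power $\ell^a\geq n$, the element $h=A^{\ell^a}$ is diagonalizable with eigenvalues $1,\dots,1,\zeta$.

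\smallskip
\emph{Step 1: $G$ is irreducible.} Let $W$ be a proper nonzero stable subspace. Since $A-B$ has rank one, $A$ and $B$ agree on $W$ or on $V/W$. This is impossible, because they have no common eigenvalue.

It follows that the reduction of the hypergeometric monodromy representation does not depend on the lattice. By \eqref{eq:pullback}, the group in the lemma is, up to scalars and conjugation, a subgroup of index at most two of $G$. As $\SL_n(k)$ is perfect, it suffices to prove that $G\supset\SL_n(k)$.

\smallskip
\emph{Step 2: $G$ is primitive.} Suppose that $G$ permutes transitively the summands of a decomposition $V=V_1\oplus\dots\oplus V_r$ with $r\geq2$. If a pseudo-reflection moves a summand, then the summands are lines, it induces a transposition, and it has the eigenvalue $-1$. So $h$ preserves each summand. It acts nontrivially on exactly one of them, say $V_1$.

Since $A$ commutes with $h$, it preserves $V_1$ and $V_2\oplus\dots\oplus V_r$. But $A$ has only two Jordan blocks, of sizes $1$ and $n-1$, with eigenvalues $\zeta$ and $1$. Hence $V_1$ is a line, and $G$ is monomial.

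The permutations induced by $A$ and $B$ have at most two cycles each, again because there are two Jordan blocks. Neither is an $n$-cycle, since all the roots of a polynomial $X^n-b$ have the same multiplicity and $n\geq3$. So both have two cycles, and they have the same sign. The pseudo-reflection $A^{-1}B$ then induces an even permutation, which must be trivial. Thus $G$ has the same two orbits as $A$, a contradiction.

As a consequence, \emph{a normal subgroup of $G$ which contains a pseudo-reflection is irreducible}. Indeed, $V$ is isotypic for it by Clifford's theorem, and the multiplicity divides $\rk(g-1)$ for each of its elements $g$.

\smallskip
\emph{Step 3: $G$ contains a transvection.} The conjugates of $h$ generate an irreducible group, so two of them, $h_1$ and $h_2$, do not commute. Write $h_i=1+v_i\otimes f_i$, and let $g\neq1$ be their commutator. If $v_1,v_2$ are proportional, or if $f_1,f_2$ are, then $g$ is a transvection. Otherwise, the group $R=\langle h_1,h_2\rangle$ preserves the plane $P=\langle v_1,v_2\rangle$ and acts trivially on $V/P$. It also acts trivially on $Q=\ker f_1\cap\ker f_2$, which has codimension two.

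Assume first that $V=P\oplus Q$. If $R$ is reducible on $P$, then $g$ is a transvection. If $R$ is irreducible on $P$, its image in $\PGL(P)$ is a non-cyclic group generated by two elements of order $N>5$. It is therefore not dihedral, and not isomorphic to $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$. By Dickson's classification, its order is divisible by $\ell$. An element of $R$ of order $\ell$ is a transvection.

Assume now that $P\cap Q$ contains a vector $w\neq0$. Choose $e\in\ker f_1\smallsetminus Q$. Then $V$ is the direct sum of $\langle w,v_1,e\rangle$ and a subspace of $Q$. In the basis $(w,v_1,e)$, the group $R$ is upper triangular and $h_1=\diag(1,\zeta,1)$. Let $b,b'$ be the entries of the unipotent matrix $g$ just above the diagonal. If $bb'=0$, then $g$ is a transvection. If $bb'\neq0$, the commutator of $g$ and $h_1gh_1^{-1}$ differs from the identity only by the corner entry $\pm(\zeta-\zeta^{-1})bb'$, so it is a transvection.

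\smallskip
\emph{Step 4.} Let $H$ be generated by the transvections of $G$. It is normal in $G$, hence irreducible. By \cite{ZS}, a finite irreducible group generated by transvections, in dimension $n\geq3$ and odd characteristic $\ell$, is conjugate to $\Sp_n(\FF_q)$, $\SU_n(\FF_q)$ or $\SL_n(\FF_q)$ for some power $q$ of $\ell$.

Since $h$ normalizes $H$, a scalar multiple of $h$ is, in these three cases, symplectic, unitary, or defined over $\FF_q$. Its eigenvalues are then permuted by $\gamma\mapsto\gamma^{-1}$, $\gamma\mapsto\gamma^{-q}$ or $\gamma\mapsto\gamma^q$. The two eigenvalues have different multiplicities, so each is fixed, and so is their ratio $\zeta$. Assumption \ref{ass:split} excludes the first two cases. In the third one, $k\subset\FF_q$. As $H\subset\SL_n(k)$, we conclude that $H=\SL_n(k)$.
\end{proof}

\section{Ordinary fibres}\label{sec:ordinary}

Let $L/\QQ_p$ be finite. We call an $n$-dimensional $p$-adic representation of $G_L$ \emph{ordinary} if it is potentially semistable and upper triangular, with diagonal characters equal to $1,\eps^{-1},\dots,\eps^{1-n}$ on an open subgroup of inertia. If $p\equiv1\bmod 2N$, the completions of $K^+$, $K$ and $E$ at the places above $p$ are all equal to $\QQ_p$.

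\begin{lemma}\label{lem:ordinary}
Let $p\equiv1\bmod2N$ be a large enough prime. Let $v$ and $\lambda'$ be places of $K^+$ and $E$ above $p$. Then there is a non-empty, open, Galois-stable subset $\Omega_v\subset U(\ov{K^+_v})$ such that $M_{u,\lambda'}$ is an ordinary representation of $G_L$ whenever $L/K_v^+$ is finite and $u\in\Omega_v\cap U(L)$.
\end{lemma}

\begin{proof}
We choose a place of $K$ above $v$ and a place $\lambda\nmid p$ of $E$, and we consider $\cH_\lambda$ in characteristic $p$. We extend the valuation $\lambda'$ to $\ov\QQ$, with value $1$ at $p$. The slopes $a_1(t)\geq\dots\geq a_n(t)$ at a closed point $t$ are the valuations of the Frobenius eigenvalues, divided by $\deg t$.

V.\,Drinfeld and K.\,Kedlaya prove the following for an indecomposable lisse sheaf with algebraic Frobenius eigenvalues on a smooth connected curve \cite[Th.\,1.3.3]{DK}. The slopes take constant values $a_1\geq\dots\geq a_n$ on a dense open set. We have $a_n\leq a_n(t)$ and $a_1(t)\leq a_1$ for all $t$. Moreover,
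\begin{equation}\label{eq:gaps}
a_i-a_{i+1}\leq1\qquad(1\leq i<n).
\end{equation}

We compute the extreme slopes with (H3). Set $m=(p-1)/2$. Modulo $\lambda'$ we have $\varphi(x)\equiv x^m$, and $\chi(x)\equiv x^d$ for some $d$. Hence, for $j\in\ZZ/2m$,
\[
\sum_{t\in\FF_p^*}t^{-j}S_\chi(t)\equiv b(j)^{n-1}\,b(j-d),\qquad b(j)=\sum_{x\in\FF_p^*}x^{-j}(1-x)^m .
\]
For $0\leq j<2m$ we have $b(j)=(-1)^{j+1}\binom mj$ in $\FF_p$. So $b$ is nonzero on exactly $m+1$ classes. Two sets of $m+1$ classes modulo $2m$ must meet, so the product above is nonzero for some $j$. It is zero for $j=m+1$. It would be constant in $j$ if $S_\chi$ modulo $\lambda'$ were supported in $\{1\}$. There is therefore a point $t\neq0,1$ at which $S_\chi(t)$ is a unit, and this gives $a_n\leq0$.

The same argument applies to $S_{\chi^{-1}}(t)$, the complex conjugate of $S_\chi(t)$. By purity, it is up to sign the sum of the numbers $p^{n-1}/\gamma$, where $\gamma$ runs through the Frobenius eigenvalues. This gives $a_1\geq n-1$. By \eqref{eq:gaps}, the generic slopes are $0,1,\dots,n-1$. By \eqref{eq:pullback}, the same holds for the reduction of $M_\lambda$ at $v$.

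A good compactification of the generic fibre of $Z\to U$ spreads out over a dense open subset $\cU$ of a model of $U$ over $\cO_{K^+}$. For $p$ large, the fibre of $\cU$ at $v$ is non-empty. Let $\Omega_v$ be the set of points which reduce into the dense open part of this fibre where the slopes are generic.

Let $u\in\Omega_v\cap U(L)$. By purity, $M_{u,\lambda'}$ injects into the cohomology of the compactification of $Z_u$. This compactification has good reduction, so $M_{u,\lambda'}$ is crystalline. By (H1), the class of $M_{u,\lambda'}$ in the Grothendieck group is, up to sign, the alternating sum of the $\kappa$-eigenspaces in the cohomology of the closed strata. These strata are smooth and projective with good reduction. The crystalline comparison theorem and \cite{KM} then show that the Frobenius slopes of $D=D_{\mathrm{cris}}(M_{u,\lambda'})$ are $0,1,\dots,n-1$. These are also its Hodge--Tate weights, by the proof of Lemma \ref{lem:hodge}.

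Let $D_i\subset D$ be the part of slope $<i$. It has rank $i$ and Newton number $i(i-1)/2$. Its Hodge number is at least the sum of the $i$ smallest weights, which is $i(i-1)/2$. Weak admissibility of $D$ forces equality, so $D_i$ corresponds to a subrepresentation. We obtain a full flag, whose $i$-th graded piece is a crystalline $\QQ_p$-valued character of weight $i-1$. Such a character is an unramified twist of $\eps^{1-i}$.
\end{proof}

\section{End of the proof of Theorem \ref{th:motives}}\label{sec:end1}

\begin{lemma}\label{lem:dense}
Let $\ell$ be large enough in terms of $n$. If the reduction of a compact subgroup of $\GL_n(\ov\ZZ_\ell)$ contains $\SL_n(\FF_\ell)$, then its Zariski closure contains $\SL_n$.
\end{lemma}

\begin{proof}
For $\ell>n$, the adjoint representation of $\SL_n(\FF_\ell)$ on matrices of trace zero is absolutely irreducible. So the subgroup acts irreducibly on $\mathfrak{pgl}_n(\ov\QQ_\ell)$, and its image in $\PGL_n$ is either Zariski dense or finite. A finite image would have an abelian normal subgroup of index bounded in terms of $n$, by Jordan's theorem. For $\ell$ large, it could not have $\PSL_n(\FF_\ell)$ as a subquotient.
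\end{proof}

We take $N=6$, so that $K^+=\QQ$ and $E=\QQ(\sqrt{-3})$. For every $u\in U(\QQ)$, the compatible system $(M_{u,\lambda})$ satisfies (a) and (b), by Section \ref{sec:descent} and Lemma \ref{lem:hodge}.

Fix a large prime $\ell\equiv1\bmod6$ and a place $\lambda_0\mid\ell$. Assumption \ref{ass:split} holds for it. Let $L$ be any number field. By Lemma \ref{lem:monodromy} and Hilbert's irreducibility theorem \cite[Ch.\,3]{SerreTopics}, the image of $G_L$ on $\ov M_{u,\lambda_0}$ contains $\SL_n(\FF_\ell)$ for all $u\in U(\QQ)$ outside a thin set. We choose such points $u_1,u_2,\dots$ inductively, taking for $L$ at each step a field which splits all the previous representations $\ov M_{u_i,\lambda_0}$. The projective residual representations then have distinct kernels, so no two of the systems are twists of each other.

Let $u$ be one of these points. Let $G_\lambda$ be the Zariski closure of the image of $G_\QQ$ on the semisimplification of $M_{u,\lambda}\otimes\ov E_\lambda$. By Lemmas \ref{lem:dense} and \ref{lem:hodge}(iii), we have $G_{\lambda_0}=\GL_n$.

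The rank of $G_\lambda$ is the dimension of the Zariski closure of the set of characteristic polynomials of Frobenius, so it does not depend on $\lambda$. By a theorem of Serre, neither does the group of connected components (see \cite[Lem.\,5.3.1]{BLGGT}). Hence $G_\lambda$ is a connected reductive subgroup of rank $n$ of $\GL_n$. It is thus a block diagonal group $\GL_{n_1}\times\dots\times\GL_{n_r}$.

The determinant of each block is a Hodge--Tate character of $G_\QQ$, so it is a power of $\eps$ up to a character of finite order. These $r$ determinants are multiplicatively independent, which forces $r=1$. This proves (c). \qed

\section{End of the proof of Theorem \ref{th:potential}}\label{sec:end2}

We recall the three results which are needed.

\begin{enumerate}[\rm(A)]
\item (Moret-Bailly \cite{MB}, in the form of \cite[Prop.\,2.1]{HSBT}.) Let $Y'$ be a smooth geometrically connected variety over $\QQ$ with $Y'(\RR)\neq\emptyset$. Let $\Omega\subset Y'(\ov\QQ_p)$ be non-empty, open and Galois-stable. Then $Y'$ has a point over a totally real Galois extension $F_1/\QQ$ whose image under every embedding $F_1\to\ov\QQ_p$ lies in $\Omega$. One can take $F_1$ linearly disjoint from any given number field.

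\item Let $C/\QQ$ be an elliptic curve without complex multiplication, and let $F'$ be totally real. Then the compatible system $\Sym^{n-1}H^1(C)|_{G_{F'}}$ is attached to a regular algebraic cuspidal automorphic representation of $\GL_n(\Ad_{F'})$. This follows from the modularity of $C$, base change to $F'$ \cite{Dieulefait}, and symmetric power functoriality for Hilbert modular forms \cite{NT}.

\item (\cite[Th.\,6.1.2]{ACC}, in weight $0$.) Let $F'$ be totally real, let $p>n$, and fix $\iota':\ov\QQ_p\simeq\CC$. Let $r:G_{F'}\to\GL_n(\ov\QQ_p)$ be unramified almost everywhere and ordinary at each place above $p$. Assume that:
\begin{itemize}
\item $\ov r$ is absolutely irreducible and decomposed generic, and $\ov r(G_{F'(\zeta_p)})$ is enormous;
\item $\ov r(\sigma)$ is scalar for some $\sigma\in G_{F'}\smallsetminus G_{F'(\zeta_p)}$;
\item $\ov r\simeq\ov r_{\iota'}(\pi)$ for an $\iota'$-ordinary regular algebraic cuspidal $\pi$.
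\end{itemize}
Then $r\simeq r_{\iota'}(\Pi)$ for a regular algebraic cuspidal $\Pi$ of weight $0$.
\end{enumerate}
Here $\ov r$ is decomposed generic if some prime $q\neq p$ splits completely in $F'$ and, at each place above $q$, the representation $\ov r$ is unramified and no two of its Frobenius eigenvalues have ratio $q$. For $p>2n+1$, the group $\Sym^{n-1}\SL_2(\FF_p)$ is absolutely irreducible and enormous (see \cite[\S3.2]{GN} and \cite[\S7.1]{ACC}).

\subsection*{Choice of $N$ and $p$}

Let $L/\QQ$ be a finite Galois extension containing $F^{\mathrm{av}}$ and the splitting field of $\ov\rho$. Let $k_0\subset k_1$ be finite subfields of $\ov\FF_\ell$ such that $\ov\rho$ takes values in $\GL_n(k_0)$ and every element of $k_0$ is an $n$-th power in $k_1$.

By Zsigmondy's theorem, every large integer $f$ is the order of $\ell$ modulo some prime, and this prime exceeds $f$. We can thus choose distinct primes $N_1,N_2$, not dividing $2n\ell$ and unramified in $L$, such that the order of $\ell$ is divisible by $[k_1:\FF_\ell]$ modulo $N_1$ and is odd modulo $N_2$. We set $N=N_1N_2$. We fix an embedding $E\to\ov\QQ_\ell$, which defines a place $\lambda$. Assumption \ref{ass:split} holds for $\lambda$, and its residue field $k$ contains $k_1$. The fields $K$ and $L$ are linearly disjoint.

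Fix an elliptic curve $C/\QQ$ without complex multiplication. By \cite{Serre72,Serre81}, there are arbitrarily large primes $p\equiv1\bmod2Nn$ at which $C$ has good ordinary reduction and for which $G_\QQ\to\GL(C[p])$ is onto. We take one which is larger than $|k|$ and $2n+1$, is unramified in $LK$, and satisfies Lemma \ref{lem:ordinary}.

Every nontrivial quotient of $\GL_2(\FF_p)$ has a nontrivial quotient which factors through the determinant. So every nontrivial Galois subextension of $\QQ(C[p])$ is ramified at $p$, and $\QQ(C[p])$ is linearly disjoint from $LK$.

We fix an embedding $E\to\QQ_p$, which defines a place $\lambda'$ satisfying Assumption \ref{ass:split}. We choose $\iota':\ov\QQ_p\simeq\CC$ so that $\iota$ and $\iota'$ induce the same embedding of $E$ in $\CC$. Finally, we set
\[
\ov s=\Sym^{n-1}H^1(C_{\ov\QQ},\FF_p).
\]
This representation is odd, and its determinant is $\eps^{-n(n-1)/2}$.

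\subsection*{A covering of $U$ with real points}

Let $F_0=FK^+$, which is totally real. Consider the two homomorphisms
\[
\theta=(\ov M_\lambda,\ov M_{\lambda'}),\quad\theta_0=(\ov\rho,\ov s):\qquad\pi_1(U_{F_0})\longrightarrow\PGL_n(k)\times\PGL_n(\FF_p).
\]
The second one factors through $G_{F_0}$. Let $\cG=\PSL_n(k)\times\PSL_n(\FF_p)$. The quotient of the target by $\cG$ is given by the two determinants modulo $n$-th powers.

We claim that $\theta$ and $\theta_0$ agree in this quotient. By Lemma \ref{lem:hodge}(iii), $\det\ov M_\lambda$ and $\det\ov\rho$ take values in $k_0^*\mu_N$. This group consists of $n$-th powers in $k$, since $k\supset k_1$ and $N$ is prime to $n$. By the same lemma, $\det\ov M_{\lambda'}/\det\ov s$ takes values in $\mu_{2N}$. This group consists of $n$-th powers in $\FF_p$, since $p\equiv1\bmod2Nn$. The claim follows.

We can therefore let $\pi_1(U_{F_0})$ act on the set $\cG$ by
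\[
\sigma\cdot g=\theta_0(\sigma)\,g\,\theta(\sigma)^{-1}.
\]
Let $Y\to U_{F_0}$ be the corresponding finite \'etale covering. A point of $Y$ over a field $F'\supset F_0$, lying above $u\in U(F')$, is an element of $\cG$ which conjugates $\theta$ at $u$ into $\theta_0$ on $G_{F'}$. Such a point gives characters $\psi,\psi'$ of $G_{F'}$ with
\begin{equation}\label{eq:congruences}
\ov M_{u,\lambda}\otimes\psi\simeq\ov\rho|_{G_{F'}},\qquad\ov M_{u,\lambda'}\otimes\psi'\simeq\ov s|_{G_{F'}}.
\end{equation}

\begin{lemma}\label{lem:Y}
The curve $Y$ is geometrically connected, and it has a point at every real place of $F_0$.
\end{lemma}

\begin{proof}
Consider the commutator subgroup of the image under $\theta$ of the geometric fundamental group. It lies in $\cG$, and it maps onto both factors by Lemma \ref{lem:monodromy}. These factors are non-isomorphic simple groups. By Goursat's lemma, the subgroup is $\cG$. Hence the geometric fundamental group acts transitively on the fibre of $Y$.

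At a real place, $U(\RR)$ is a circle minus two points. Choose a point on it, and let $\sigma\in\pi_1(U_{F_0})$ be the corresponding complex conjugation. Since $\ell$ and $p$ are odd, Lemma \ref{lem:hodge}(ii) shows that $\ov M_\lambda(\sigma)$ and $\ov M_{\lambda'}(\sigma)$ are balanced involutions. So are $\ov\rho(\sigma)$ and $\ov s(\sigma)$. Up to sign, any two balanced involutions are conjugate under $\GL_n$. They are even conjugate under $\SL_n$, because the determinant is onto on the centralizer of a diagonal matrix. Hence $\sigma$ has a fixed point in $\cG$.
\end{proof}

\subsection*{Automorphy}

We apply (A) to the Weil restriction $Y'=\Res_{F_0/\QQ}Y$, which is allowed by Lemma \ref{lem:Y}. The set $Y'(\ov\QQ_p)$ is a product indexed by the embeddings $F_0\to\ov\QQ_p$. We take for $\Omega$ the product of the inverse images of the sets $\Omega_v$ of Lemma \ref{lem:ordinary}. We obtain a totally real Galois extension $F_1/\QQ$, linearly disjoint from $LK\QQ(C[p])$, and a point of $Y$ over
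\[
F'=F_1F_0=FF_1K^+ .
\]
The field $F'$ is totally real and Galois over $F$. Since $F_1K^+$ and $L$ are linearly disjoint over $\QQ$, the fields $F'$ and $L$ are linearly disjoint over $F$.

Let $u\in U(F')$ be the image of our point. We lift the characters $\psi,\psi'$ of \eqref{eq:congruences} to characters of finite order, denoted in the same way, and we set $r=M_{u,\lambda'}\otimes\psi'$. Then $\ov r\simeq\ov s|_{G_{F'}}$, and $r$ is ordinary at each place above $p$ by Lemma \ref{lem:ordinary}.

Let us check the other hypotheses of (C). The Galois extension $F_1LK$ of $\QQ$ contains $F'$ and is linearly disjoint from $\QQ(C[p])$. So $G_{F'}$ acts on $H^1(C_{\ov\QQ},\FF_p)$ through all of $\GL_2(\FF_p)$, and $G_{F'(\zeta_p)}$ acts through $\SL_2(\FF_p)$. This has the following consequences.
\begin{itemize}
\item The group $\ov r(G_{F'(\zeta_p)})$ is absolutely irreducible and enormous.
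\item Let $a$ generate $\FF_p^*$. An element of $G_{F'}$ acting as $\diag(a,a)$ has scalar image under $\ov r$ and does not fix $\zeta_p$.
\item By Chebotarev's theorem, there is a prime $q\neq p$ of good reduction for $C$, split completely in $F_1LK$, whose Frobenius acts as $\diag(a,a^{-1})$. Then $q\equiv1\bmod p$. The ratios of the Frobenius eigenvalues on $\ov r$ are the numbers $a^{2j}$ with $0<|j|<n$, and none of them is $1$. So $\ov r$ is decomposed generic.
\end{itemize}
Finally, let $\pi$ be given by (B). Then $\ov r_{\iota'}(\pi)\simeq\ov r$. Since $C$ has good ordinary reduction at $p$, the representation $\pi$ is unramified above $p$ and $\iota'$-ordinary.

By (C) and a twist by $\psi'^{-1}$, we get $M_{u,\lambda'}\simeq r_{\iota'}(\Pi_1)$ for a regular algebraic cuspidal $\Pi_1$ of weight $0$. The system $(M_{u,\lambda})$ is compatible, and $\iota,\iota'$ agree on $E$. Hence $r_\iota(\Pi_1)$ is the semisimplification of $M_{u,\lambda}\otimes\ov\QQ_\ell$. Let $\Pi$ be the twist of $\Pi_1$ by the Hecke character of finite order attached to $\psi$. By \eqref{eq:congruences}, we have $\ov r_\iota(\Pi)\simeq\ov\rho|_{G_{F'}}$. \qed

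\begin{proof}[Proof of the corollary]
Take for $\ov\rho$ one of the representations $\ov M_{u,\lambda_0}$ of $G_\QQ$ found in Section \ref{sec:end1}. It is odd by Lemma \ref{lem:hodge}(ii), and its image contains $\SL_n(\FF_\ell)$. We apply Theorem \ref{th:potential} with $F^{\mathrm{av}}$ equal to its splitting field. The image of $\ov r_\iota(\Pi)$ still contains $\SL_n(\FF_\ell)$, so the Zariski closure of the image of $r_\iota(\Pi)$ contains $\SL_n$ by Lemma \ref{lem:dense}. By the construction of $\Pi$ and Lemma \ref{lem:hodge}(iii), the determinant of $r_\iota(\Pi)$ has infinite order. The closure is therefore $\GL_n$.
\end{proof}

\end{document}
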